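# Poisson approximation of large cycles in critical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In critical high-dimensional Bernoulli percolation, a large box contains many macroscopic clusters, but only a bounded number of them contain a macroscopic cycle. Carpenter and Werner conjectured that these cycles converge to a Brownian loop soup. We prove the conjecture, with intensity $1/2$, for the nearest-neighbour model in dimensions $d\ge 11$ and for sufficiently spread-out models in dimensions $d>6$. First, we prove convergence of parametrized curves, where time counts the edges of a cycle that cannot be bypassed. Then we mark each cycle with the parameter at which it is born, and obtain massive loop soups just below the critical point.

**Keywords:** critical percolation, Brownian loop soup, Poisson approximation, BK inequality, incipient infinite cluster.

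**MSC Classification:** 60K35, 60G55, 60F17, 60J65, 82B43.

## Introduction

Above six dimensions, large critical percolation clusters look like trees. A box of side $N$ contains about $N^{d-6}$ clusters of diameter comparable to $N$ [1], and a typical large cluster is now known to converge to a Brownian embedding of the continuum random tree [3]; see also [7]. This limit does not see cycles, because the proportion of large clusters with a large cycle tends to zero. Nevertheless, such clusters exist, and they carry all the macroscopic cycles of the configuration.

Long cycles on high-dimensional tori were studied in [15]. On $\mathbb Z^d$, Carpenter and Werner [4] proved that the number of clusters with a macroscopic cycle in a box is tight and non-degenerate, and that each has essentially one such cycle. They obtained subsequential limits in the Hausdorff topology and conjectured that the limit is a Brownian loop soup [18]. Lupu and Werner [20] proved a statement of this kind for loop-soup clusters on cable graphs, using a switching identity special to that model. To our knowledge, for Bernoulli percolation neither the uniqueness of the limit nor its law was known. We go beyond [4] in three ways:

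1. We prove convergence along the full sequence and identify the limit as the Brownian loop soup with intensity $1/2$, for every lattice considered.
2. The convergence holds for curves with a natural time parametrization, and not only for sets.
3. We determine the joint limit of the cycles and their birthtimes, which describes the whole window $p=p_c-O(N^{-2})$.

Our strategy comes from the work of Hirsch, Lundbye and Otto [14] on large-lifetime cycles in planar Čech complexes. There, the obstacle to Poisson approximation is the clustering of large cycles. They remove it by showing that a second cycle forces an extra connected set to occur *disjointly* from the first, and then applying the BK inequality. We use this idea twice: for two cycles that overlap, and for two cycles joined by a path. Both bounds are of order $N^{6-d}$.

Three further ingredients are needed here. Menger's theorem replaces planarity. Since our cycles are as large as the window, the deletion of one cluster replaces spatial stabilization. Finally, the intensity measure has to be computed, which we do by cutting a cycle at several edges and factorizing the resulting probability. The use of the incipient infinite cluster to factorize moments is due to Chatterjee, Chinmay, Hanson and Sosoe [5, 6, 7], and a pivotal clock for open paths appears in [3].

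Section 1 fixes notation and Section 2 states the theorems. Section 3 describes the structure of large cycles and proves tightness. Section 4 identifies the limit. Section 5 verifies the model assumptions, and Section 6 gives two examples.

## 1. Preliminaries

### Percolation and disjoint occurrence

Let $d>6$. Equip $\mathbb Z^d$ with the nearest-neighbour edges, or with the spread-out edges $\{x,y\}$, $0<\|x-y\|_\infty\le L_0$. Let $\Delta$ be the degree and $L$ the largest Euclidean length of an edge. Under $P_p$, edges are open independently with probability $p$. We write $P=P_{p_c}$ and $\tau(x,y)=P(x\leftrightarrow y)$. A connection *off $D$* uses no vertex of $D$. The closed Euclidean ball is $B(x,r)$, and $B_r=B(0,r)$.

The BK inequality states that increasing events occur on disjoint finite sets of open edges with probability at most the product of their probabilities [11, Section 2.3]. Put $\langle x\rangle=|x|\vee1$ and $g(x)=\langle x\rangle^{2-d}$. We use the elementary bounds

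$$
\sum_{x\in B_r}g(x-y)\le Cr^2\Big(1+\frac{|y|}r\Big)^{2-d}\ \ (r\ge1),\qquad g*g(x)\le C\langle x\rangle^{4-d},\qquad g*g*g(x)\le C\langle x\rangle^{6-d},\tag{1.1}
$$

$$
g(x)g(y)\le Cg(x+y)\big(g(x)+g(y)\big).\tag{1.2}
$$

Constants $c,C$ may depend on fixed parameters. They never depend on $N$, or on a parameter that is about to be sent to infinity.

### Blocks, necklaces and beads

A *trail* is a walk without repeated edges, and a *circuit* is a closed trail. *Paths* and *cycles* do not repeat vertices. Every circuit is an edge-disjoint union of cycles. All diameters are Euclidean.

Consider a configuration with finite clusters. A *block* is a connected component of the union of all open cycles. Blocks are thus vertex-disjoint and 2-edge-connected. By Menger's theorem, any two vertices or edges of a 2-edge-connected graph lie on a common circuit.

Call two edges of a block equivalent if they lie on exactly the same open cycles. We call an equivalence class $S$ a *necklace* (in matroid language, a series class). If $H$ is its block, the components of $H\setminus S$ are its *beads*.

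**Lemma 1.1 (Necklaces).**

(a) *Every bead is a single vertex or is 2-edge-connected. Contracting the beads turns $H$ into a cycle with edge set $S$.*

(b) *Let $k\ge2$, and let $e_i=(b_{i-1},a_i)$, $i\in\mathbb Z/k\mathbb Z$, be distinct edges with directions. They belong to one necklace, and are traversed in this order and direction by one of its two orientations, if and only if the following holds: they are open, and after their deletion $a_i\leftrightarrow b_i$ for all $i$, in $k$ distinct clusters.*

*Proof.* Fix $e\in S$. If $f$ is a bridge of $H\setminus e$, then $\{e,f\}$ is an edge cut, so each cycle contains both edges or neither. Conversely, every $f\in S\setminus e$ is a bridge of $H\setminus e$. Hence the beads are the 2-edge-connected components of $H\setminus e$, and contracting them gives a tree. Adding $e$ leaves no bridge, so this tree is a path between the ends of $e$. This proves (a).

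The forward implication in (b) follows from (a), since no path outside $H$ joins two vertices of $H$. Conversely, the $e_i$ and the $k$ connections form a cycle. The only open edges leaving the $i$th cluster are $e_i$ and $e_{i+1}$, so a cycle through one $e_i$ contains them all. ∎

We call a tuple as in (b) *aligned*. The two vertices, possibly equal, at which $S$ enters and leaves a bead are its *terminals*.

**Example 1.2 ("The detour").** Take a long cycle and add a second path between the ends of a short arc. There are three necklaces: the arc, the new path and the rest of the cycle. The last has one non-trivial bead, formed by the other two, and it lies on both long cycles. Thus a necklace represents a large cycle together with its local modifications.

### Loops and point processes

A *rooted loop* is a non-constant continuous map $w:\mathbb R/T\mathbb Z\to\mathbb R^d$ with duration $T=T(w)\in(0,\infty)$. We use the metric

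$$|\log(T/T')|+\sup_{s\in[0,1]}|w(sT)-w'(sT')|.$$

The Polish space $\mathcal L$ of *loops* is the quotient by time shifts and time reversal. The Fréchet distance $d_F$ between closed curves is the infimum of the uniform distance over all reparametrizations.

Let $\mathcal L_K$ consist of the loops contained in $B_K$ with diameter at least $1/K$. Point processes on $\mathcal L$ are finite on each $\mathcal L_K$. We write $\xi_N\Rightarrow\xi$ if $\xi_N(F)\to\xi(F)$ in distribution for every bounded continuous $F\ge0$ that vanishes outside some $\mathcal L_K$. A sequence is tight if, for each $K$ and with probability arbitrarily close to one, its atoms in $\mathcal L_K$ are bounded in number and lie in a fixed compact set [17, Chapter 4].

### The Brownian loop soup

Let $\mathbb B^T_x$ be the law of the standard Brownian bridge from $x$ to $x$ of duration $T$, and put

$$\mu^\bullet=\int_{\mathbb R^d}\int_0^\infty(2\pi T)^{-d/2}\,\mathbb B_x^T\,dT\,dx.$$

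The *Brownian loop measure* $\mu$ is the image of $T^{-1}\mu^\bullet$ in $\mathcal L$. It is invariant under translations and Brownian scaling, and finite on each $\mathcal L_K$. The *loop soup with intensity $1/2$* is the Poisson point process $\zeta$ with intensity measure $\frac12\mu$. This is the intensity associated with the Gaussian free field [19]. We write $G(x)=c_d|x|^{2-d}$ for the Green function of Brownian motion.

## 2. Main results

We work under three assumptions.

- **A1:** There is $A\in(0,\infty)$ with $\tau(0,x)\sim A|x|^{2-d}$ as $|x|\to\infty$.
- **A2:** For all $p\le p_c$ and all $x$, we have $P_p(0\leftrightarrow x)\le Cg(x)\exp(-c(p_c-p)^{1/2}|x|)$.
- **A3:** There is a probability measure $\nu$ such that $P(E\mid 0\leftrightarrow V\text{ off }D)\to\nu(E)$ as $n\to\infty$, for each cylinder event $E$. The convergence is uniform over finite $V,D\subseteq\mathbb Z^d\setminus B_n$ for which the conditioning event has positive probability.

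All three are known for the nearest-neighbour model with $d\ge11$ and for sufficiently spread-out models with $d>6$; see Section 5. Assumption A1 gives $cg\le\tau(0,\cdot)\le Cg$. It also implies that all clusters are finite, by the FKG inequality and uniqueness of the infinite cluster.

### 2.1. The critical point

Let $\sigma>0$ and $h=\sigma N^{-2}$. For a necklace $S$, list the midpoints of its edges in cyclic order and divide them by $N$. Let $\gamma_S$ be the piecewise linear loop that takes time $h$ between consecutive points, so that $T(\gamma_S)=h|S|$. Necklaces with a constant loop are discarded.

**Theorem 2.1 ("Necklaces → Loop soup").** *Under A1–A3, there is $\sigma\in(0,\infty)$ such that, as $N\to\infty$,*

$$\xi_N=\sum_S\delta\{\gamma_S\}\ \Rightarrow\ \zeta .$$

The next theorem transfers this limit to all large open cycles.

**Theorem 2.2 ("Cycles → Loop soup").** *Assume A1–A3.*

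(a) *Fix $K\ge1$ and $\varepsilon>0$. Call an open cycle large if it meets $B_{KN}$ and has diameter at least $N/K$. With probability tending to one:*

- *every large cycle $\Gamma$ contains exactly one necklace $S$ with $\operatorname{diam}\gamma_S\ge1/(2K)$;*
- *this necklace satisfies $d_F(\Gamma/N,\gamma_S)\le\varepsilon$;*
- *two large cycles lie in the same cluster if and only if they have the same such necklace.*

(b) *Let $U\subseteq\mathbb R^d$ be bounded, open and convex, and let $r>0$. From each cluster that has an open cycle in $NU$ of diameter greater than $rN$, select one such cycle by any rule. The selected cycles, divided by $N$, converge in distribution, as a finite point process for $d_F$, to the loops of $\zeta$ in*

$$\mathcal L(U,r)=\{\gamma:\gamma\subseteq U,\ \operatorname{diam}\gamma>r\}.$$

### 2.2. The near-critical window

Give the edges independent uniform labels in $[0,1]$, and call an edge $p$-open if its label is at most $p$. The *birthtime* $b_S$ of a necklace $S$ of the $p_c$-open graph is the least $p$ for which a $p$-open cycle contains $S$. Put $\lambda_S=(p_c-b_S)/(p_ch)$.

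**Theorem 2.3 ("(Necklaces, Birthtimes) → Poisson").** *Under A1–A3, the process $\sum_S\delta\{(\gamma_S,\lambda_S)\}$ converges to the Poisson point process on $\mathcal L\times[0,\infty)$ with intensity measure*

$$\tfrac12\,\mu(d\gamma)\,T(\gamma)e^{-\lambda T(\gamma)}\,d\lambda .$$

*Here test functions vanish outside some $\mathcal L_K\times[0,\infty)$. In particular, for $\lambda\geq 0$, Theorem 2.2(b) holds at $p=p_c(1-\lambda h)$ with $\zeta$ replaced by the Poisson process of intensity $\frac12e^{-\lambda T}\mu$.*

**Remark 2.4** (*Concerning Theorems 2.1–2.3*).

1. *Proof:* Disjoint occurrence shows that a large block is one necklace with small beads, which leads to tightness. Deleting the cluster of one large cycle is unlikely to affect the others, which gives the Poisson property. The moments of the intensity measure are computed from Lemma 1.1(b).
2. *Intensity:* Each marked edge of a necklace contributes the same lattice-dependent factor, and this factor is absorbed by the clock $\sigma$. What remains is the factor $1/2$ from the two orientations.
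3. *Earlier work:* Tightness of the number of large cycles, and their uniqueness within a cluster in the Hausdorff sense, are due to [4]. We prove the versions that we need directly.
4. *Scope:* We obtain no rate of convergence. For the nearest-neighbour model with $7\le d\le10$, the theorems are conditional on A1.

## 3. Structure of large blocks

Here we prove that $(\xi_N)$ is tight, for any $\sigma>0$. The lemmas are stated in Sections 3.1 and 3.2, applied in Section 3.3, and proved in Section 3.4.

### 3.1. Regular circuits

Let $\mathcal R(N,K,\Lambda)$ be the following event: whenever a segment of an open circuit starts in $B_{KN}$ and has $n\le N^2$ edges, its endpoints are at distance at most $\Lambda N^{1/2}n^{1/4}$.

**Lemma 3.1 (Regularity).** *For all $K\ge1$ and $\alpha>0$, there is $\Lambda$ with $P(\mathcal R(N,K,\Lambda))\ge1-\alpha$ for all $N\ge 1$.*

A trail visits each vertex at most $\Delta$ times. Hence, for $r>0$ and $\delta=\min\{1,(r/\Lambda)^4\}/\Delta$, the event $\mathcal R(N,K,\Lambda)$ implies:

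$$
\begin{gathered}\text{a segment of an open circuit that starts at }x\in B_{KN}\text{ and leaves }B(x,rN)\\ \text{visits at least }\delta N^2\text{ vertices of }B(x,rN).\end{gathered}\tag{3.1}
$$

Call a block *$K$-large* if it meets $B_{KN}$ and has diameter at least $N/K$. Let $V_K$ be the set of vertices in $K$-large blocks.

**Lemma 3.2 (Large blocks).** *For all $K\ge1$ and $\alpha>0$, there is $M$ such that, for large $N$,*

$$P\big(V_K\subseteq B_{MN},\ |V_K|\le MN^2\big)\ge1-\alpha .$$

### 3.2. Excluding multiple cycles

An *$s$-theta* consists of vertices $u,v$ and three edge-disjoint open trails from $u$ to $v$, at least two of which have diameter greater than $s$. We allow $u=v$ and trivial trails. The next two lemmas play the role of the disjoint-occurrence argument of [14].

**Lemma 3.3 (Thetas).** *For all $M\ge1$ and $\varepsilon>0$, the probability that $B_{MN}$ contains an $\varepsilon N$-theta tends to zero.*

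**Lemma 3.4 (One necklace).** *Let $H$ be a block of diameter greater than $6s$ that contains no $s$-theta. Then $H$ has a necklace $S$ whose beads all have diameter at most $2s$. Every cycle in $H$ of diameter greater than $2s$ contains $S$, and every other necklace of $H$ lies in a bead of $S$.*

Given $K$ and $\alpha$, Lemmas 3.1–3.3 provide $M$ and $\Lambda$ such that, for every $0<\varepsilon\le1/(20K)$, the event

$$
\mathcal G_K=\mathcal R(N,M,\Lambda)\cap\{V_K\subseteq B_{MN},\ |V_K|\le MN^2\}\cap\{\text{no }\varepsilon N\text{-theta in }B_{MN}\}\tag{3.2}
$$

has probability at least $1-\alpha$ for large $N$.

On $\mathcal G_K$, Lemma 3.4 with $s=\varepsilon N$ gives each $K$-large block a *main necklace*. Its diameter is at least $4N/(5K)$. Its beads, and all other necklaces of the block, have diameter at most $N/(10K)$.

In each bead of a main necklace $S$, fix two edge-disjoint paths $Q,Q'$ between the terminals, trivial if the terminals coincide. The paths $Q$ and the edges of $S$ form a cycle $\Gamma_S$. Let $Z_R$ be the total number of edges in those $Q$ that have more than $R$ edges, summed over all $K$-large blocks.

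**Lemma 3.5 (Long beads).** *We have $\displaystyle\lim_{R\to\infty}\limsup_{N\to\infty}N^{-2}\,\mathbb E[Z_R;\mathcal G_K]=0$.*

### 3.3. Tightness

**Proposition 3.6.** *The sequence $(\xi_N)$ is tight.*

*Proof.* Fix $K$, let $N$ be large, and work on $\mathcal G_{2K}$. If $\gamma_S\in\mathcal L_K$, then $S$ is the main necklace of a $2K$-large block. By (3.1), $\Gamma_S$ has at least $\delta N^2$ vertices. So there are at most $M/\delta$ such necklaces, and each has $T(\gamma_S)\le\sigma M$.

Let $0<t<\delta/2$. By Lemma 3.5, we can choose $R$ so that $Z_R\le tN^2$ outside an event of arbitrarily small probability. Then $(R+1)|S|\ge\delta N^2/2$, which bounds $T(\gamma_S)$ from below. Moreover, any $j$ consecutive edges of $S$ lie on a segment of $\Gamma_S$ with at most $j(R+1)+tN^2$ edges. By regularity,

$$
\sup_{|u-u'|\le r}|\gamma_S(u)-\gamma_S(u')|\le\Lambda\big((R+1)(r/\sigma+3N^{-2})+t\big)^{1/4}
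$$

whenever the bracket is at most one. The right side is made arbitrarily small by choosing first $t$, then $R$, then $r$, and finally $N$. The Arzelà–Ascoli criterion gives tightness. ∎

### 3.4. Proof of Lemmas 3.1 to 3.5

*Proof of Lemma 3.1.* We use a chaining argument in the style of Garsia, Rodemich and Rumsey. If open edges are deleted independently with probability $1/(2n)$, a given path with at most $n$ edges survives with probability at least $1/2$. Hence A2 gives

$$
P(0\leftrightarrow x\text{ by a path with at most }n\text{ edges})\le Cg(x)e^{-c|x|/\sqrt n}.\tag{3.3}
$$

Let $\Lambda_0\ge1$. For $1\le 2^m\le N^2$, put $\rho_m=\Lambda_0N^{1/2}2^{m/4}$. Call $(u,v)$ *$m$-bad* if $u\in B_{(K+13\Lambda_0)N}$, $|u-v|>\rho_m$, and $u,v$ are joined by two edge-disjoint open paths, one with at most $2^{m+1}$ edges. Let $Y_m$ count these pairs.

With $q_m=N2^{-m/2}\ge1$, we have $\rho_m=\Lambda_02^{m/2}\sqrt{q_m}$. By BK and (3.3),

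$$
4^{-m}\mathbb EY_m\le C(K+\Lambda_0)^d\,4^{-m}N^d\rho_m^{4-d}e^{-c\Lambda_0\sqrt{q_m}}\le C(K+\Lambda_0)^dq_m^de^{-c\Lambda_0\sqrt{q_m}} .
$$

The $q_m$ form a geometric sequence, so the sum over $m$ tends to zero as $\Lambda_0\to\infty$, uniformly in $N$. Choose $\Lambda_0$ so that, with probability at least $1-\alpha$,

$$2\Delta^2\sum_m4^{-m}Y_m<1.\tag{3.4}$$

Assume (3.4). Let $x_0,\dots,x_n$ be a segment of an open circuit with $x_0\in B_{KN}$ and $n\le N^2$, and let $2^k\le n<2^{k+1}$. For $0\le m\le k$, choose independent uniform indices $i_m\in\{0,\dots,2^m-1\}$ and $j_m\in\{n-2^m+1,\dots,n\}$. Consider the chain

$$0=i_0,\ i_1,\dots,i_k,\ j_k,\dots,j_1,\ j_0=n.$$

Give the steps $(i_m,i_{m+1})$ and $(j_{m+1},j_m)$ level $m$, and give $(i_k,j_k)$ level $k$. A step of level $m$ spans at most $2^{m+1}$ edges, and its pair of vertices is $m$-bad with probability at most $\Delta^24^{-m}Y_m$. By (3.4), some chain has no bad step.

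We have $2\sum_{m\le k}\rho_m\le13\rho_k\le13\Lambda_0N$. By induction along this chain, its vertices therefore stay in $B_{(K+13\Lambda_0)N}$, and each step of level $m$ has length at most $\rho_m$. Hence $|x_n-x_0|\le13\rho_k$, and we may take $\Lambda=13\Lambda_0$. ∎

*Proof of Lemma 3.2.* Let $M\ge8K$. Choose $\Lambda$, independently of $M$, so that $\mathcal R(N,K,\Lambda)$ and $\mathcal R(MN,1,\Lambda)$ have probability close to one, and work on both events.

If a block meets $B_{KN}$ and leaves $B_{MN}$, then so does a circuit. By (3.1), this circuit has at least $\delta N^2$ vertices in $B_{2KN}$. Applying (3.1) at scale $MN$, from the vertex just before its first exit from $B_{MN}$, we also find $\delta M^2N^2$ vertices outside $B_{MN/2}$.

Each vertex of the first kind is joined to each of the second by two edge-disjoint paths. By BK, the expected number of such pairs is at most $C(KN)^d(MN)^{4-d}$. Markov's inequality bounds the probability by $CK^d\delta^{-2}M^{2-d}$, which is small for large $M$.

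Fix such an $M$, and work on $\{V_K\subseteq B_{MN}\}\cap\mathcal R(N,M,\Lambda')$ with $\Lambda'$ large. Each $x\in V_K$ lies on a circuit that reaches distance $N/(2K)$ from $x$. By (3.1), $x$ is doubly connected to at least $\delta'N^2$ vertices at distance at least $N/(4K)$. The expected number of such pairs in $B_{MN}$ is at most $CN^4$. So $|V_K|/N^2$ has bounded expectation on this event, and it remains to enlarge $M$. ∎

*Proof of Lemma 3.3.* Work on $\mathcal R(N,M,\Lambda)$. The two large trails of a theta form a circuit, and each has a vertex at distance greater than $\varepsilon N/2$ from $u$. By (3.1), each contains at least $\delta N^2$ vertices at distance at least $\varepsilon N/4$ from $u$.

Choose such a vertex $x$ on the first trail and $y$ on the second. The connections $u\leftrightarrow x$, $x\leftrightarrow v$, $u\leftrightarrow y$, $y\leftrightarrow v$ and $u\leftrightarrow v$ occur disjointly. By BK and Markov's inequality, the probability of a theta on $\mathcal R(N,M,\Lambda)$ is at most

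$$
\frac{CN^{2(2-d)}}{\delta^2N^4}\sum_{u,v,x,y\in B_{MN}}g(x-v)g(y-v)g(u-v)\le CN^{6-d}.
$$

Lemma 3.1 completes the proof. ∎

*Proof of Lemma 3.4.* Call a cycle *small* if its diameter is at most $2s$.

Let $\Gamma\subseteq H$ be a circuit of diameter greater than $2s$, and let $e$ be an edge of $H$ outside $\Gamma$. Contracting $\Gamma$ and applying Menger's theorem gives a trail through $e$ that is edge-disjoint from $\Gamma$ and has both ends $u,v$ on $\Gamma$. The circuit splits into two trails from $u$ to $v$, one of which has diameter greater than $s$. Since there is no $s$-theta, the other one and the trail through $e$ have diameter at most $s$. Therefore

$$
\text{every edge of }H\text{ outside }\Gamma\text{ lies on a small cycle, and }\operatorname{diam}H\le\operatorname{diam}\Gamma+2s.\tag{3.5}
$$

Let $S$ be the set of edges of $H$ that lie on no small cycle. Suppose that a component of $H\setminus S$ has diameter greater than $2s$. Adding small cycles one at a time, we find a connected union of small cycles with diameter in $(2s,4s]$. It is 2-edge-connected, so it contains a circuit of the same diameter. Then (3.5) gives $\operatorname{diam}H\le6s$, a contradiction.

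Thus all components of $H\setminus S$ have diameter at most $2s$, and $S\neq\emptyset$. By (3.5), each cycle that is not small contains $S$, whereas small cycles avoid $S$. Every edge outside $S$ lies on a small cycle. So $S$ is a necklace, and every other necklace lies on a small cycle, hence in a bead. ∎

*Proof of Lemma 3.5.* Let $z$ be a vertex of a path $Q\subseteq\Gamma_S$ that has more than $R$ edges and terminals $a,b$. The cycle $\Gamma_S$ reaches distance $2N/(5K)$ from $a$. By (3.1), it has at least $\delta N^2$ vertices $x$ at distance at least $N/(10K)$ from the bead of $Q$.

The two parts of $Q$ determined by $z$, the path $Q'$, and the two parts of $\Gamma_S\setminus Q$ determined by $x$ are edge-disjoint. After possibly exchanging $a$ and $b$, the part from $a$ to $z$ has more than $R/2$ edges. Such a path exists with probability at most $\min\{\tau(a,z),t_R\}$, where $t_R\to0$ is the probability that the cluster of the origin has more than $R/2$ vertices.

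Apply BK and sum over $a,x\in B_{MN}$ to get

$$
\delta N^2\,\mathbb E[Z_R;\mathcal G_K]\le CN^{2d}N^{2(2-d)}\sum_{z,b\in\mathbb Z^d}\min\{g(z),t_R\}\,g(b-z)g(b).
$$

By (1.1) and dominated convergence, the last sum tends to zero as $R\to\infty$. ∎

## 4. Convergence to the loop soup

We now identify the subsequential limits of $(\xi_N)$. Section 4.1 deals with their intensity and Section 4.2 with the Poisson property. The theorems follow in Section 4.3, and the lemmas are proved in Section 4.4.

### 4.1. The intensity measure

For vertices $a_i,b_i$, $i\in\mathbb Z/k\mathbb Z$, put

$$\Pi(\mathbf a,\mathbf b)=P(a_i\leftrightarrow b_i\text{ for all }i,\text{ in }k\text{ distinct clusters}).$$

If $k\ge2$ and the $e_i=(b_{i-1},a_i)$ are distinct edges, this event forces them to be closed. Lemma 1.1(b) therefore gives the exact identity

$$
P\big((e_1,\dots,e_k)\text{ is aligned}\big)=\Big(\frac{p_c}{1-p_c}\Big)^k\,\Pi(\mathbf a,\mathbf b).\tag{4.1}
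$$

**Lemma 4.1 (Factorization).** *There is $\kappa:\mathbb Z^d\to[0,1]$ with the following property. Fix $k\ge2$, $K\geq 1$ and $y_1,\dots,y_k\in\mathbb Z^d$. Uniformly over $a_i\in B_{KN}$ at mutual distances at least $N/K$, and with $b_{i-1}=a_i-y_i$,*

$$\frac{\Pi(\mathbf a,\mathbf b)}{\prod_i\tau(a_i,b_i)}\longrightarrow\prod_i\kappa(y_i).$$

*Moreover, $\kappa(y)>0$ for some neighbour $y$ of the origin.*

From now on, $\sigma\in(0,\infty)$ is defined by

$$
\sigma A\,\frac{p_c}{1-p_c}\sum_{y\sim0}\kappa(y)=c_d.\tag{4.2}
$$

For $k\ge2$, let $\mathcal F_k$ consist of the continuous, compactly supported $f:(\mathbb R^d)^k\to[0,\infty)$ that vanish near the diagonal $\{x_1=\dots=x_k\}$. For a rooted loop $w$, put

$$I_f(w)=\int_{0<t_2<\dots<t_k<T}f(w(0),w(t_2),\dots,w(t_k))\,dt_2\cdots dt_k .$$

For $\gamma\in\mathcal L$, let $\pi_\gamma$ be the measure of mass $2T(\gamma)$ on its rooted versions, obtained by summing over both orientations and integrating over the root time. Put $J_f(\gamma)=\int I_f\,d\pi_\gamma$.

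Since $\mu^\bullet$ is invariant under re-rooting and reversal, $\frac12\int\pi_\gamma\,\mu(d\gamma)=\mu^\bullet$. The Markov property then gives Kac's moment formula

$$
\tfrac12\mu(J_f)=\mu^\bullet(I_f)=\int f(x_1,\dots,x_k)\prod_{i\in\mathbb Z/k\mathbb Z}G(x_{i+1}-x_i)\,dx .\tag{4.3}
$$

The discrete counterpart of $J_f$ is

$$J_f^N(S)=h^k\sum f(\bar e_1/N,\dots,\bar e_k/N),$$

where the sum runs over the aligned tuples in $S$ and $\bar e$ is the midpoint of $e$. This is a Riemann sum, so

$$
\gamma_{S_N}\to\gamma\ \text{ in }\mathcal L\quad\Longrightarrow\quad J_f^N(S_N)\to J_f(\gamma).\tag{4.4}
$$

**Lemma 4.2 (Moments).** *Every subsequential limit $\xi$ of $(\xi_N)$ satisfies $\mathbb E\xi(J_f)=\frac12\mu(J_f)$ for all $k\ge2$ and $f\in\mathcal F_k$.*

**Lemma 4.3 (Uniqueness).** *If a measure $m$ on $\mathcal L$ satisfies $m(J_f)=\frac12\mu(J_f)$ for all such $f$, then $m=\frac12\mu$.*

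### 4.2. The Poisson property

Call a necklace *$K$-admissible* if it lies in $B_{KN}$ and at least $N^4/K$ pairs of its vertices are at distance at least $N/K$. Let $Y$ be the number of $K$-admissible necklaces, and let $Y(x)$ count those in the cluster of $x$.

**Lemma 4.4 (No clustering).** *For fixed $K$, we have $\mathbb EY^2\le C$ and $\sup_x\mathbb EY(x)\le CN^{4-d}$. The probability that some cluster contains two $K$-admissible necklaces tends to zero.*

**Lemma 4.5 (Poisson approximation).** *Fix $K$. Let $F_N\ge0$ be uniformly bounded functions of a necklace, viewed as a cyclically ordered set of edges, that vanish unless it is $K$-admissible. Then*

$$\mathbb E\exp\Big(-\sum_SF_N(S)\Big)-\exp\Big(-\mathbb E\sum_S\big(1-e^{-F_N(S)}\big)\Big)\longrightarrow0 .$$

### 4.3. Proof of Theorems 2.1 to 2.3

*Proof of Theorem 2.1.* By Proposition 3.6, it suffices to identify a subsequential limit $\xi$. Lemmas 4.2 and 4.3 give $\mathbb E\xi=\frac12\mu$.

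Let $F\ge0$ be bounded and continuous, and vanish outside $\mathcal L_K$. Choose $\phi\in\mathcal F_2$ with $\phi(x,y)\ge1$ whenever $x,y\in B_K$ and $|x-y|\ge1/K$. Then $J_\phi>0$ on $\mathcal L_K$. Put $\chi(t)=\min\{1,(t-1)_+\}$ and, for $j\ge1$,

$$F^{(j)}=F\,\chi(jJ_\phi),\qquad F_N(S)=F(\gamma_S)\,\chi\big(jJ^N_\phi(S)\big).$$

For fixed $j$ and some $K'$, the function $F_N$ vanishes unless $S$ is $K'$-admissible.

By (4.4) and Skorokhod's representation, the two sums in Lemma 4.5 converge in distribution to $\xi(F^{(j)})$ and $\xi(1-e^{-F^{(j)}})$. The second sum is bounded in $L^2$ by Lemma 4.4, so its expectation converges too. Hence

$$\mathbb Ee^{-\xi(F^{(j)})}=\exp\big(-\tfrac12\mu(1-e^{-F^{(j)}})\big).$$

Since $F^{(j)}\uparrow F$, the process $\xi$ has the Laplace functional of $\zeta$. ∎

*Proof of Theorem 2.2.* (a) Work on $\mathcal G_K$, with a small parameter $\varepsilon'$ in (3.2). A large cycle $\Gamma$ lies in a $K$-large block. By Lemma 3.4, it contains the main necklace $S$. For large $N$, this is the only necklace of the block with $\operatorname{diam}\gamma_S\ge1/(2K)$. The cycle traverses $S$ in cyclic order and stays in one bead between consecutive edges. Thus $d_F(\Gamma/N,\gamma_S)\le2\varepsilon'+L/N$.

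The loops of the main necklaces lie in $\mathcal L_{K'}$ for $K'=\max\{M,2K\}$. By tightness, they lie in a compact subset with probability close to one. Choose $\phi$ as in the preceding proof, for $K'$. By (4.4), their values $J^N_\phi(S)$ are then bounded below for large $N$. So they are all $K''$-admissible for some $K''$, and Lemma 4.4 places them in different clusters with probability tending to one. As $\alpha$ in (3.2) is arbitrary, (a) follows.

(b) The boundary of $\mathcal L(U,r)$ is contained in

$$\{\operatorname{diam}\gamma=r\}\cup\{\gamma\subseteq\overline U,\ \gamma\not\subseteq U\}.$$

Each of these two sets has uncountably many disjoint images under dilations about a point of $U$. Since $\mu$ is scale-invariant and $\sigma$-finite, both sets are null. Theorem 2.1 therefore gives convergence of the restrictions to $\mathcal L(U,r)$.

It also shows that $\xi_N$ is unlikely to have a loop within $d_F$-distance $\varepsilon$ of both this set and its complement, if $\varepsilon$ is small and $N$ is large. When there is no such loop, (a) with large $K$ matches the selected cycles bijectively with the atoms of $\xi_N$ in $\mathcal L(U,r)$, with error at most $\varepsilon$. ∎

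*Proof of Theorem 2.3.* Condition on a critical configuration in $\mathcal G_{2K}$. Lowering the parameter to $p_c(1-\lambda h)$ deletes each open edge independently with probability $\lambda h$. The marks of main necklaces are conditionally independent, because they depend on different blocks.

For $\lambda_S\ge\lambda$, it is necessary that all edges of $S$ survive. This has probability

$$(1-\lambda h)^{|S|}=e^{-\lambda T(\gamma_S)}+o(1).$$

It is sufficient that, in addition, one of $Q,Q'$ survives in each bead. Separating the beads with $|Q|>R$, we see that this additional requirement fails with probability at most

$$\lambda hZ_R+(\lambda h)^2R\sum|Q'|\le\lambda hZ_R+(\lambda h)^2RMN^2 .$$

By Lemma 3.5, this bound tends to zero in probability as $N\to\infty$ and then $R\to\infty$.

So the marks are asymptotically independent exponential variables with rates $T(\gamma_S)$. Theorem 2.1 and the marking theorem give the first claim. The second follows by keeping the marks $\lambda_S\ge\lambda$ and arguing as for Theorem 2.2(b). ∎

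### 4.4. Proof of Lemmas 4.1 to 4.5

*Proof of Lemma 4.1.* Write $\tau_*=\prod_i\tau(a_i,b_i)$. Let $C_R(x)$ be the vertex set of the cluster of $x$ inside $B(x,R)$. Let $\mathsf{Cl}(D)$ be the event that all edges touching the finite set $D$ are closed. For $a\ne b$,

$$P(a\leftrightarrow b\text{ off }D)=P(a\leftrightarrow b\mid\mathsf{Cl}(D)).\tag{4.5}$$

*Two ends:* Let $E$ be a cylinder event, and let $F$ be $\mathsf{Cl}(D)$ or $\{C_R(0)=D\}$. We claim that their translates satisfy

$$P(E+a,\ F+b\mid a\leftrightarrow b)\to\nu(E)\nu(F)\qquad\text{as }|a-b|\to\infty.\tag{4.6}$$

Partition $F+b$ according to the state $\eta$ of the edges touching $D+b$. Given $\eta$, the event $a\leftrightarrow b$ equals $\{a\leftrightarrow V\text{ off }D+b\}$. Here $V=\{b\}\setminus(D+b)$ in the first case. In the second case, $V$ consists of the vertices outside $D+b$ joined to it by an open edge.

This connection event and $E+a$ depend only on the other edges. So A3 gives

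$$P(E+a,\eta,a\leftrightarrow b)=(\nu(E)+o(1))\,P(\eta,a\leftrightarrow b).$$

Summing over $\eta$ and applying A3 at $b$ proves (4.6).

*Localization:* Let $\omega_1,\dots,\omega_k$ be independent critical configurations, and let $C_j$ be the cluster of $a_j$ in $\omega_j$. Recursively, let $\tilde C_j\subseteq C_j$ be the cluster of $a_j$ in $\omega_j$ off $\tilde C_1\cup\dots\cup\tilde C_{j-1}$. Revealing clusters one at a time shows that

$$\Pi(\mathbf a,\mathbf b)=P(\mathcal E),\qquad\mathcal E=\{b_j\in\tilde C_j\text{ for all }j\}.$$

Call $(b_i,a_{i+1})$ a *junction* of the index pair $(i,i+1)$ for $i<k$, and call $(a_1,b_k)$ a junction of $(1,k)$. For $i<j$, let $D_{ij}$ be the union of the sets $C_R(u)$, taken in $\omega_i$, over the junctions $(u,v)$ of $(i,j)$. Put

$$\mathcal E_R=\Big\{a_j\leftrightarrow b_j\text{ in }\omega_j\text{ off }\bigcup_{i<j}D_{ij},\text{ for all }j\Big\}.$$

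Sum over the finitely many values of the local clusters, and apply (4.5) and (4.6) in each $\omega_j$. This gives

$$
\frac{P(\mathcal E_R)}{\tau_*}\to\kappa_R(-y_1)\prod_{j=2}^k\kappa_R(y_j),\qquad\kappa_R(y)=\sum_D\nu(C_R(0)=D)\,\frac{\nu(\mathsf{Cl}(D-y))}{P(\mathsf{Cl}(D-y))}.
$$

By A3, $\nu$ is invariant under $x\mapsto-x$, so $\kappa_R$ is even. The last ratio is the limit of $P(0\leftrightarrow x\text{ off }D-y)/\tau(0,x)$ as $|x|\to\infty$. It lies in $[0,1]$ and decreases in $D$. Hence $\kappa_R$ decreases to a limit $\kappa$ as $R\to\infty$.

*Error:* Both $\mathcal E$ and $\mathcal E_R$ imply $\mathcal E^*=\{b_j\in C_j\text{ for all }j\}$. Consider two events within $\mathcal E^*$.

- $\mathcal B_1$: for some $i<j$, an $\omega_j$-open path from $a_j$ to $b_j$ contains a vertex $z\in C_i\setminus D_{ij}$.
- $\mathcal B_2$: for some $i<j<k$, the cluster $C_i$ meets $B(b_j,R)$.

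On $\mathcal E_R\setminus\mathcal B_1$, the $j$th path avoids all earlier $C_i$, so $\mathcal E$ holds. On $\mathcal E\setminus\mathcal B_2$, we have $D_{ij}\subseteq\tilde C_i$ for all $i<j$, so $\mathcal E_R$ holds. It thus suffices to bound $P(\mathcal B_1)+P(\mathcal B_2)$.

If $b_i,z\in C_i$, then some vertex $w$ is joined disjointly to $a_i$, $b_i$ and $z$ in $\omega_i$. By BK, (1.1) and (1.2), we get $P(\mathcal B_2)\le CR^dN^{4-d}\tau_*$. Similarly, for given $i<j$, the contribution of $(w,z)$ to $P(\mathcal B_1)$ is at most

$$
C\tau_*\sum_{u\in\{a_i,b_i\}}\sum_{v\in\{a_j,b_j\}}g(u-w)g(w-z)g(z-v).\tag{4.7}
$$

If $(u,v)$ is not a junction, then $|u-v|\ge N/(2K)$ for large $N$, and its term sums over $w,z$ to $O(N^{6-d})$. For a junction, the sum converges and does not depend on $N$.

Fix $1\le r<R$. The pairs $(w,z)$ that do not lie in $B(u,r)^2$ for any junction $(u,v)$ of $(i,j)$ therefore contribute at most $C\tau_*(N^{6-d}+s_r)$, where $s_r\to0$ as $r\to\infty$.

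Now let $w,z\in B(u,r)$ for such a junction. Since $z\notin C_R(u)$ in $\omega_i$, one of the paths from $w$ to $u$ and from $w$ to $z$ leaves $B(u,R)$. It is disjoint from the path joining $w$ to the other point of $\{a_i,b_i\}$. By BK, these pairs contribute at most $Cr^{2d}P(0\leftrightarrow B_{R-r}^c)\tau_*$.

Letting $N$, then $R$, then $r$ tend to infinity proves the factorization.

*Positivity:* We use a finite-energy argument in the spirit of [2]. Take $k=2$ and $y_1=y_2=y$. On $\mathcal E^*\setminus\mathcal E$, an $\omega_2$-open path from $a_2$ to $b_2$ meets $C_1$. Summing (4.7) over all $w,z$ gives

$$\kappa(y)^2\ge1-C\langle y\rangle^{6-d}.$$

Fix $y$ with $\kappa(y)>0$, and a lattice path $b_1=v_0,\dots,v_n=a_2$ of fixed shape. In a configuration counted by $\Pi$, open the edges of this path in order. Stop just before the first edge $\{v_j,v_{j+1}\}$ whose opening would connect $a_1$ to $b_2$. Then $a_1\leftrightarrow v_j$ and $v_{j+1}\leftrightarrow b_2$ in distinct clusters. Hence

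$$\Pi\big((a_1,a_2),(b_1,b_2)\big)\le\sum_{j<n}p_c^{-j}\,\Pi\big((a_1,v_{j+1}),(v_j,b_2)\big).$$

In the limit, $\kappa(y)\le\sum_{j<n}p_c^{-j}\kappa(v_{j+1}-v_j)$, so one of these terms is positive. ∎

*Proof of Lemma 4.2.* Put $X_N=\sum_SJ^N_f(S)$. For a large fixed $K$, let

$$\Sigma_k=N^{-2k}\sum\prod_{i\in\mathbb Z/k\mathbb Z}g(a_{i+1}-a_i),$$

where the sum runs over the $k$-tuples in $B_{KN}$ with diameter at least $N/K$.

If $x,x'$ lie in the cubes of side $1/N$ around $a/N,a'/N$, then $N^{d-2}g(a-a')\le C|x-x'|^{2-d}$. The function $\prod_i|x_{i+1}-x_i|^{2-d}$ is integrable on compact sets that avoid the diagonal. Indeed, at each point of such a set one factor is bounded, and the others form a chain that can be integrated successively. Thus $\Sigma_k\le C$.

*First moment:* We use (4.1). By BK, $\Pi(\mathbf a,\mathbf b)\le C\prod_ig(a_{i+1}-a_i)$, so the preceding bound allows dominated convergence. Lemma 4.1 and A1 give the limit at tuples of distinct points. By (4.2) and (4.3), we obtain $\mathbb EX_N\to\frac12\mu(J_f)$.

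*Second moment:* Two necklaces in different blocks lie on disjoint cycles. Two necklaces in the same block, equal or not, lie on a common circuit, because a circuit through one edge of a necklace contains all its edges. Sum over the order in which this circuit visits the $2k$ marked vertices. Then BK gives

$$\mathbb EX_N^2\le C(\Sigma_k^2+\Sigma_{2k})\le C.\tag{4.8}$$

*Passing to the limit:* Let $\chi_M(\gamma)=\min\{1,(M+1-\sup_t|\gamma(t)|)_+\}$ and $X_N^M=\sum_S\chi_M(\gamma_S)J_f^N(S)$. By (4.4), $X_N^M$ converges in distribution to $\xi(\chi_MJ_f)$ along the subsequence. By (4.8), the means converge.

Lemma 3.2 shows that $\limsup_NP(X_N\ne X_N^M)\to0$ as $M\to\infty$. By Cauchy–Schwarz and (4.8), also $\limsup_N\mathbb E[X_N-X_N^M]\to0$. Monotone convergence in $M$ finishes the proof. ∎

*Proof of Lemma 4.3.* Put $m^\bullet=\int\pi_\gamma\,m(d\gamma)$ and fix $\phi\in\mathcal F_2$. Consider the finite measures $\rho_1=I_\phi m^\bullet$ and $\rho_2=I_\phi\mu^\bullet$. Let $\mathcal A$ be the linear span of $1$ and the functions

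$$\Psi(w)=\int_{0<t_1<\dots<t_j<T}\prod_{i=1}^j\psi_i(w(t_i))\,dt,\qquad0\le\psi_i\in C_c(\mathbb R^d).$$

Splitting a product of integrals according to the order of the times shows that $\mathcal A$ is an algebra. It also shows that $I_\phi\Psi=I_f$ for some $f\in\mathcal F_{j+2}$. Hence $\rho_1$ and $\rho_2$ have the same finite integrals on $\mathcal A$, and $\mathcal A\subseteq L^2(\rho_i)$.

For $0\le\psi\in C_c(\mathbb R^d)$, let $T_\psi=\int_0^T\psi(w(t))\,dt$. The continuum version of (1.2) gives

$$\int G(x-z)\psi(z)G(z-y)\,dz\le CG(x-y).$$

So (4.3) yields $\rho_i(T_\psi^j)\le(j+1)!\,C^{j+1}$, and $T_\psi$ has an exponential moment.

For $\Psi\in\mathcal A$, the two functions $z\mapsto\rho_i(\Psi e^{-zT_\psi})$ are therefore analytic on a half-plane $\operatorname{Re}z>-c$. They have the same Taylor series at zero, so they coincide. Letting $\psi\uparrow1$ gives

$$\rho_1(\Psi e^{-nT})=\rho_2(\Psi e^{-nT}),\qquad n=1,2,\dots$$

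These integrands are bounded and continuous, and together with the constants they span an algebra. This algebra separates rooted loops. Indeed, it determines $T$. Taking $\psi_1,\dots,\psi_{j-1}$ equal to one on a large ball, it also determines all integrals $\int_0^Tt^{j-1}\psi_j(w(t))\,dt$, and hence $w$.

On a Polish space, such an algebra determines finite measures [9, Theorem 3.4.5]. Thus $\rho_1=\rho_2$. Countably many sets $\{I_\phi>0\}$ cover all rooted loops, so $m^\bullet=\mu^\bullet$. Dividing by $2T$ and projecting to $\mathcal L$ gives $m=\frac12\mu$. ∎

*Proof of Lemma 4.4.* Call $(y,z)$ a *far pair* if $y,z\in B_{KN}$ and $|y-z|\ge N/K$. A vertex belongs to at most $\Delta$ necklaces. Hence $Y$ is at most $CN^{-4}$ times the number of far pairs that lie on a common necklace. The argument for (4.8) gives $\mathbb EY^2\le C(\Sigma_2^2+\Sigma_4)\le C$.

By (1.1),

$$q(w):=N^{-4}\sum_{(y,z)\text{ far}}\tau(w,y)\tau(y,z)\tau(z,w)\le CN^{2-d}(1+|w|/N)^{4-2d}.$$

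Thus $\sum_wq(w)\le CN^2$. Splitting at $|w-x|=N$ also gives

$$\sup_x\sum_w\tau(x,w)q(w)\le CN^{4-d}.$$

If $x$ is connected to an admissible necklace, take a cycle through the necklace and a shortest open path from $x$ to this cycle, ending at $w$. The path and the three arcs determined by $w$ and a far pair are edge-disjoint. By BK,

$$\mathbb EY(x)\le C\sum_w\tau(x,w)q(w)\le CN^{4-d}.$$

Suppose that two admissible necklaces lie in different blocks of one cluster. Then two disjoint cycles through them, and a path between these cycles, occur disjointly. The probability of this is at most

$$C\sum_{w,w'}q(w)\tau(w,w')q(w')\le CN^{6-d}.$$

Finally, on $\mathcal G_K$ an admissible necklace is the main necklace of its block, so no block contains two. The probability of $\mathcal G_K$ can be made arbitrarily close to one. ∎

*Proof of Lemma 4.5.* We use a Palm coupling, as in the Chen–Stein method. For a graph $\mathcal C$, let $X(\mathcal C)$ be the sum of $F_N$ over its necklaces. Write $X=X(\omega)$ and, for $t\in[0,1]$,

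$$\varphi(t)=\mathbb Ee^{-tX},\qquad a(t)=\mathbb E\sum_SF_N(S)e^{-tF_N(S)}.$$

Given that $\mathcal C$ is a cluster of $\omega$, the configuration off its vertices is ordinary percolation. With an independent copy $\omega'$ of $\omega$, we therefore have

$$
-\varphi'(t)=\mathbb E\sum_{\mathcal C\text{ cluster of }\omega}X(\mathcal C)e^{-tX(\mathcal C)}\,e^{-tX(\omega'\setminus\mathcal C)},\tag{4.9}
$$

where $\omega'\setminus\mathcal C$ is obtained by deleting the vertices of $\mathcal C$.

Each admissible necklace of $\omega'$ or of $\omega'\setminus\mathcal C$ lies in a $K$-large block of $\omega'$. If $\mathcal C$ avoids $V_K(\omega')$, these blocks are unchanged, and $X(\omega'\setminus\mathcal C)=X(\omega')$. Hence replacing $X(\omega'\setminus\mathcal C)$ by $X(\omega')$ changes (4.9) by at most

$$P(|V_K|>MN^2)\,\mathbb EX+CMN^2\sup_x\mathbb EY(x)\le CP(|V_K|>MN^2)+CMN^{6-d}.$$

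By Lemma 3.2, this vanishes as $N\to\infty$ and then $M\to\infty$.

After the replacement, (4.9) equals $\varphi(t)\,\mathbb E\sum_{\mathcal C}X(\mathcal C)e^{-tX(\mathcal C)}$. The last sum equals the sum defining $a(t)$ unless some cluster contains two admissible necklaces. Both sums are at most $CY$. By Cauchy–Schwarz and Lemma 4.4,

$$\varphi'(t)=-a(t)\varphi(t)+o(1)\qquad\text{uniformly in }t\in[0,1].$$

Since $a\ge0$ and $\varphi(0)=1$, it follows that $\varphi(1)=\exp(-\int_0^1a(t)\,dt)+o(1)$. This is the claim. ∎

## 5. Verifying assumptions

**Proposition 5.1 (Nearest-neighbour model).** *For $d>6$, assumption A1 implies A2 and A3. All three hold for $d\ge11$.*

*Proof.* Assumption A1 for $d\ge11$ is due to Hara [12] and Fitzner and van der Hofstad [10]. If $d>6$ and $cg\le\tau(0,\cdot)\le Cg$, then A2 is [16, Theorem 1.1].

Under the same hypotheses, [5, Theorem 1.1] states the following. Suppose that $V_n\cup D_n$ avoids $[-n,n]^d$, and that $0$ can be joined to $V_n$ in $\mathbb Z^d\setminus D_n$. Then $P(\,\cdot\mid0\leftrightarrow V_n\text{ off }D_n)$ converges weakly to a measure $\nu$. Interleaving two sequences shows that $\nu$ does not depend on the sequence. A failure of the uniformity in A3 would produce a sequence that violates this theorem. ∎

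**Proposition 5.2 (Spread-out model).** *Assumptions A1–A3 hold for $d>6$ and sufficiently large $L_0$.*

*Proof.* Assumption A1 is proved in [13]. Since [5] also covers this edge set, A3 follows as above. Assumption A2 is the near-critical two-point bound of Duminil-Copin and Panis [8], whose decay length is of order $(p_c-p)^{-1/2}$. (The corresponding bound in [16] is stated for a range measured in the $\ell^1$ norm.) ∎

## 6. Examples

Throughout this section, $U$ is bounded, open and convex, and $r>0$.

**Example 6.1 ("Largest cycle").** By Theorem 2.2, the number of clusters with an open cycle in $NU$ of diameter greater than $rN$ converges to a Poisson variable with mean $\frac12\mu(\mathcal L(U,r))$. The same holds for the clusters of percolation restricted to $NU$, since cycles with the same necklace share edges. If $D_N$ is the largest diameter of an open cycle in $NU$, then

$$P(D_N\le rN)\longrightarrow\exp\big(-\tfrac12\mu(\mathcal L(U,r))\big).$$

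No lattice-dependent constant appears in this limit.

**Example 6.2 ("First cycle").** Let $p_N$ be the least $p$ for which $NU$ contains a $p$-open cycle of diameter greater than $rN$. By Theorem 2.3, for every $\lambda\ge0$,

$$
P\big(p_N>p_c(1-\lambda\sigma N^{-2})\big)\longrightarrow\exp\Big(-\frac12\int_{\mathcal L(U,r)}e^{-\lambda T(\gamma)}\,\mu(d\gamma)\Big).
$$
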